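\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Aut}{{\rm Aut}}

\begin{document}

\title[Automorphisms of a minimal shift of zero entropy]{The automorphism group of a minimal shift of zero entropy is amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37B10, 43A07, 68R15}

\begin{abstract}
Cyr and Kra proved that if the complexity of a minimal subshift is stretched exponential with exponent less than $1/2$, then its automorphism group is amenable and all of its finitely generated, torsion free subgroups have subexponential growth. We give a short, elementary proof of this theorem, based on a finite graph that records which automorphisms carry one cylinder set onto another. The proof of amenability uses only that the entropy is zero, and so it also establishes their conjecture that every minimal subshift of zero entropy has an amenable automorphism group.
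\end{abstract}

\maketitle

\section{Zero entropy and the automorphism group}

Let $(X,\sigma)$ be a subshift over a finite alphabet, let $P_X(n)$ be the number of words of length $n$ that occur in $X$, and let $\Aut(X)$ be the group of homeomorphisms of $X$ commuting with $\sigma$. This group is countable~\cite{Hedlund}. When the entropy is positive it can be far from amenable: for a nontrivial mixing shift of finite type, it contains a nonabelian free group~\cite{BLR}.

Slow growth of $P_X$ leaves much less room. For an infinite minimal shift of linear complexity, $\Aut(X)$ is virtually $\Z$ (see~\cite{CQY,CKlinear,DDMP}). For a much larger class of shifts, Cyr and Kra proved:

\begin{theorem}[{Cyr and Kra~\cite[Theorem 1.1]{CK}}]\label{th:CK}
Let $(X,\sigma)$ be a minimal shift with $\log P_X(n)=o(n^\beta)$ for some $\beta<1/2$. Then $\Aut(X)$ is amenable, and each of its finitely generated, torsion free subgroups has subexponential growth.
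\end{theorem}

They conjectured that amenability holds for all minimal shifts of zero entropy. Frisch and Tamuz~\cite{FT} showed that the automorphism groups of these shifts are sofic. Without minimality, amenability was obtained for $P_X(n)=o(n^2/\log^2 n)$ by Cyr and Kra~\cite{CKslow}, who built on their proof of Theorem~\ref{th:CK}, and then for $P_X(n)=o(n^2/\log n)$ by Pavlov and Schmieding~\cite{PS}.

We give a simpler proof of Theorem~\ref{th:CK}, which strengthens both of its conclusions. The first becomes the conjectured statement, of which we know no earlier proof:

\begin{theorem}\label{th:amenable}
If $(X,\sigma)$ is a minimal shift with $\log P_X(n)=o(n)$, then $\Aut(X)$ is amenable.
\end{theorem}

The second extends to the endpoint $\beta=1/2$:

\begin{theorem}\label{th:growth}
Let $0<\beta<1$ and let $(X,\sigma)$ be a minimal shift with $\log P_X(n)=o(n^\beta)$. Then the growth function $\gamma$ of any finitely generated, torsion free subgroup of $\Aut(X)$ satisfies
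$$
\log\gamma(k)=o\bigl(k^{\beta/(1-\beta)}\bigr).
$$
In particular, if $\log P_X(n)=o(\sqrt n)$, then every such subgroup has subexponential growth.
\end{theorem}

The hypothesis of Theorem~\ref{th:CK} implies that $\log P_X(n)=o(\sqrt n)$, and so these two results contain it. We also recover the theorem of~\cite{CK} on polynomial complexity (Corollary~\ref{cor:polynomial}).

The proof in~\cite{CK} uses estimates on doubling times to find a single word that extends uniquely a long way in both directions. It then covers the automorphisms of a given range by cosets of a finite group attached to this word, and extracts F{\o}lner sets by estimating how the number of cosets grows. The exponent $1/2$ arises in comparing the length of the word with the length of its unique extension. We use all words of length $n$ at once, joining two of them when an automorphism of range $n$ carries one cylinder set onto the other. Minimality implies that the paths in this graph represent only finitely many automorphisms (Lemma~\ref{lem:finite}). Zero entropy implies that, for suitable $n$, a given automorphism labels an edge at most of the vertices (Lemma~\ref{lem:count}). Averaging over the vertices then gives amenability. No distinguished word, coset count, or rate of growth is needed for this.

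Both lemmas have antecedents. The idea of trapping a block code between two occurrences of a word is taken from~\cite[Lemma 3.3]{CK}, where the word is preserved. The new point is that the word may change at every step. Lemma~\ref{lem:count} is a form of the count with which Frisch and Tamuz~\cite{FT} construct their sofic approximations. The averaging is modeled on the standard proof that a group with a free, hyperfinite, probability measure preserving action is amenable (see~\cite{KM}), and bounding a torsion free subgroup by a number of words follows the strategy of~\cite{CK}. None of these results is assumed below.

Our argument does not decide whether torsion free subgroups must have subexponential growth for all minimal shifts of zero entropy, and it makes essential use of minimality.

\section{Background and notation}

\subsection{Subshifts}
Let $\A$ be a finite set and define $\sigma\colon\A^\Z\to\A^\Z$ by $(\sigma x)_i=x_{i+1}$. A \emph{subshift} is a nonempty closed set $X\subset\A^\Z$ with $\sigma X=X$. For an interval $I$ of integers, $x_I$ denotes the word read in $x$ along $I$. We write
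$$
\mathcal{L}_n(X):=\{x_{[1,n]}\colon x\in X\},\qquad P_X(n):=|\mathcal{L}_n(X)|,
$$
and for $u\in\mathcal{L}_n(X)$ we define the \emph{cylinder set} $[u]:=\{x\in X\colon x_{[1,n]}=u\}$. The function $P_X$ is nondecreasing, and $X$ has \emph{zero entropy} if $\log P_X(n)=o(n)$.

The subshift is \emph{minimal} if every orbit is dense. In this case, by compactness, for each $u\in\mathcal{L}_n(X)$ there exists $L$ such that $u$ occurs in every word of $\mathcal{L}_L(X)$.

\subsection{Automorphisms}
An automorphism $\varphi$ has \emph{range $R$} if $(\varphi x)_0$ is determined by $x_{[-R,R]}$. Since $\varphi$ commutes with $\sigma$, the letter $(\varphi x)_i$ is then determined by $x_{[i-R,i+R]}$, by the same rule for every $i$. Hence only finitely many automorphisms have range $R$. Ranges add under composition, and by uniform continuity every automorphism has some range (the Curtis--Hedlund--Lyndon Theorem~\cite{Hedlund}). Thus $\Aut(X)$ is the increasing union of the sets
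$$
\Aut_R(X):=\{\varphi\in\Aut(X)\colon\varphi\text{ and }\varphi^{-1}\text{ have range }R\},\qquad R\geq 1.
$$

\subsection{Amenability and growth}
If $\mu$ is a measure on a countable group $G$ and $g\in G$, let $\mu g$ be the image of $\mu$ under right multiplication by $g$. We use Reiter's form of the definition of amenability (see~\cite[Appendix G]{BHV} for its equivalence with F{\o}lner's): $G$ is \emph{amenable} if for every finite $S\subset G$ and every $\delta>0$, there is a probability measure $\mu$ on $G$ with $\|\mu g-\mu\|_1\leq\delta$ for all $g\in S$.

If $G$ has a finite symmetric generating set $S$, its \emph{growth function} $\gamma(k)$ counts the elements that are products of at most $k$ members of $S$. The growth is \emph{subexponential} if $\log\gamma(k)=o(k)$. When $G$ is a subgroup of $\Aut(X)$, we can choose $r$ with $S\subset\Aut_r(X)$, and then
\begin{equation}\label{eq:ball}
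\gamma(k)\leq|G\cap\Aut_{rk}(X)|.
\end{equation}

\section{Amenability and growth from a graph of cylinders}

Throughout this section, $(X,\sigma)$ is a minimal subshift and we write $P$ for $P_X$.

\begin{definition}
Let $\Gamma_n$ be the labeled directed graph with vertex set $\mathcal{L}_n(X)$ that has an edge $u\xrightarrow{\varphi}v$ whenever $\varphi\in\Aut_n(X)$ and $\varphi[u]=[v]$. The \emph{label} of a path $u_0\xrightarrow{\varphi_1}u_1\xrightarrow{\varphi_2}\cdots\xrightarrow{\varphi_k}u_k$ is the automorphism $\varphi_k\cdots\varphi_1$. Let $F_u\subset\Aut(X)$ be the set of labels of all paths starting at $u$, including the identity.
\end{definition}

An edge $u\xrightarrow{\varphi}v$ comes with a reverse edge $v\xrightarrow{\varphi^{-1}}u$. Concatenating paths gives $F_v\varphi\subset F_u$ and $F_u\varphi^{-1}\subset F_v$, and so
\begin{equation}\label{eq:translate}
F_v\varphi=F_u\quad\text{whenever }u\xrightarrow{\varphi}v.
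\end{equation}

The first lemma says that ranges do not accumulate along a path:

\begin{lemma}\label{lem:finite}
For every $u\in\mathcal{L}_n(X)$, the set $F_u$ is finite.
\end{lemma}

\begin{proof}
For $w\in\mathcal{L}_n(X)$, say that $x,y\in X$ are \emph{$w$-matched} on a finite interval $I$ if $x_I=y_I$ and this word begins and ends with $w$. Suppose this holds and $w\xrightarrow{\varphi}w'$ is an edge. Since $\varphi[w]=[w']$ and $\varphi$ commutes with $\sigma$, both $\varphi x$ and $\varphi y$ read $w'$ in the first $n$ positions of $I$ and in the last $n$ positions of $I$. Any other $i\in I$ satisfies $[i-n,i+n]\subset I$, and so $(\varphi x)_i=(\varphi y)_i$ because $\varphi$ has range $n$. Thus $\varphi x$ and $\varphi y$ are $w'$-matched on the same interval $I$.

Choose $L$ such that $u$ occurs in every word of $\mathcal{L}_L(X)$. If $x,y\in X$ agree on $[-L,L]$, then they share an occurrence of $u$ in $[-L,-1]$ and another in $[1,L]$, and so they are $u$-matched on an interval containing $0$. Applying the first paragraph to each edge of a path, we obtain $(\psi x)_0=(\psi y)_0$ for all $\psi\in F_u$. Hence every element of $F_u$ has range $L$, and $F_u$ is finite.
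\end{proof}

The second lemma supplies edges:

\begin{lemma}\label{lem:count}
Suppose $n\geq R$ and $P(n+2R)\leq(1+\varepsilon)P(n)$. Then each $\varphi\in\Aut_R(X)$ labels at least $(1-3\varepsilon)P(n)$ edges of $\Gamma_n$.
\end{lemma}

\begin{proof}
Set $p=P(n)$ and $q=P(n+2R)$. The partition of $X$ according to the word $x_{[1-R,n+R]}$ has $q$ cells, and it refines both of the partitions
$$
\{[u]\colon u\in\mathcal{L}_n(X)\}\quad\text{and}\quad\{\varphi^{-1}[v]\colon v\in\mathcal{L}_n(X)\}.
$$
Each of these has $p$ cells, of which at most $q-p$ are split by the refinement. So each has at least $2p-q$ cells in common with the refinement. It follows that at least $2(2p-q)-q=4p-3q\geq(1-3\varepsilon)p$ of the $q$ cells belong to both partitions. Each such cell $[u]=\varphi^{-1}[v]$ gives an edge $u\xrightarrow{\varphi}v$.
\end{proof}

These two lemmas already give amenability:

\begin{proof}[Proof of Theorem~\ref{th:amenable}]
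Let $S\subset\Aut(X)$ be finite, let $\varepsilon>0$, and choose $R$ with $S\subset\Aut_R(X)$. There exists $n\geq R$ with $P(n+2R)\leq(1+\varepsilon)P(n)$, since otherwise $P(2Rm)\geq(1+\varepsilon)^{m-1}$ for all $m\geq1$ and the entropy is positive. By Lemma~\ref{lem:finite}, we can let $\mu_u$ be the uniform probability measure on $F_u$ and set
$$
\mu:=\frac{1}{P(n)}\sum_{u\in\mathcal{L}_n(X)}\mu_u.
$$
Fix $\varphi\in S$. By~\eqref{eq:translate}, we have $\mu_v\varphi=\mu_u$ for each edge $u\xrightarrow{\varphi}v$. The edges labeled $\varphi$ have distinct initial vertices and distinct terminal vertices, and by Lemma~\ref{lem:count} there are at least $(1-3\varepsilon)P(n)$ of them. Therefore, in the difference
$$
\mu\varphi-\mu=\frac{1}{P(n)}\Bigl(\sum_v\mu_v\varphi-\sum_u\mu_u\Bigr),
$$
all but at most $3\varepsilon P(n)$ terms of each sum cancel. Thus $\|\mu\varphi-\mu\|_1\leq6\varepsilon$ for all $\varphi\in S$, and $\Aut(X)$ is amenable.
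\end{proof}

For torsion free subgroups, it suffices to count edges:

\begin{lemma}\label{lem:torsionfree}
Let $G$ be a torsion free subgroup of $\Aut(X)$. If $n\geq R$ and $P(n+2R)\leq\frac54P(n)$, then $|G\cap\Aut_R(X)|\leq4P(n)$.
\end{lemma}

\begin{proof}
If $\varphi,\psi\in G$ both label edges from $u$ to $v$, then $\psi^{-1}\varphi$ labels a closed path at $u$. Its positive powers all lie in the finite set $F_u$, so it has finite order and $\varphi=\psi$. Hence at most $P(n)^2$ edges of $\Gamma_n$ have a label in $G$. By Lemma~\ref{lem:count}, each element of $G\cap\Aut_R(X)$ labels at least $P(n)/4$ of them.
\end{proof}

We can now prove the growth estimate, and with it the rest of Theorem~\ref{th:CK}:

\begin{proof}[Proof of Theorem~\ref{th:growth}]
Let $G$ be a finitely generated, torsion free subgroup of $\Aut(X)$. Set $\alpha=\beta/(1-\beta)$, and for $R\geq 1$ set $m=\lceil R^\alpha\rceil$. Since $(1+\alpha)\beta=\alpha$, we have $\log P(2Rm)=o(R^\alpha)$ as $R\to\infty$. In particular, $P(2Rm)<(5/4)^{m-1}$ for all large $R$. For such $R$, some $n\in\{2R,4R,\dots,2R(m-1)\}$ must satisfy $P(n+2R)\leq\frac54P(n)$. By Lemma~\ref{lem:torsionfree},
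$$
\log|G\cap\Aut_R(X)|\leq\log\bigl(4P(2Rm)\bigr)=o(R^\alpha),
$$
and the theorem follows from~\eqref{eq:ball}.
\end{proof}

Finally, the same lemma yields~\cite[Theorem 1.2]{CK}. As in that paper, we need two results from group theory, neither of which was used above. By van den Dries and Wilkie's form~\cite{VW} of Gromov's Theorem~\cite{Gromov}, a finitely generated group $G$ with $\liminf_k\gamma(k)/k^d<\infty$ for some $d$ has a nilpotent subgroup $H$ of finite index. By the Bass--Guivarc'h formula~\cite{Bass,Guivarch}, $\gamma(k)$ then lies between two positive multiples of $k^D$, where $D=\sum_i i\cdot\operatorname{rank}(H_i/H_{i+1})$ and $H=H_1\supset H_2\supset\cdots$ is the lower central series.

\begin{corollary}[Cyr and Kra]\label{cor:polynomial}
Suppose $(X,\sigma)$ is minimal and $P_X(n)=o(n^d)$ for some integer $d\geq1$. Then $\Aut(X)$ is amenable. Each finitely generated, torsion free subgroup $G$ of $\Aut(X)$ has polynomial growth of degree at most $d-1$, and has a nilpotent subgroup of finite index whose step $s$ satisfies $s(s+1)/2\leq d-1$.
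\end{corollary}

\begin{proof}
Amenability follows from Theorem~\ref{th:amenable}. Fix $m\in\N$ with $(1+1/m)^d<5/4$, and define $n_0=2m$, $R_j=\lfloor n_j/(2m)\rfloor$, and $n_{j+1}=n_j+2R_j$. Then $n_j\to\infty$ and $n_j\leq2m(1+1/m)^j$, so $P(n_j)=o((5/4)^j)$. Hence $P(n_{j+1})\leq\frac54P(n_j)$ for infinitely many $j$. Along these $j$, Lemma~\ref{lem:torsionfree} gives $|G\cap\Aut_{R_j}(X)|\leq4P(n_j)=o(R_j^d)$. Taking $k=\lfloor R_j/r\rfloor$ in~\eqref{eq:ball}, we obtain $\liminf_k\gamma(k)/k^d=0$. So $G$ has a nilpotent subgroup $H$ of finite index, and the integer $D$ is at most $d-1$.

If $H_i/H_{i+1}$ is finite, then so is each later quotient of the lower central series, and so $H_i$ is finite and hence trivial. Thus the first $s$ quotients have positive rank, and $D\geq1+2+\dots+s$.
\end{proof}

\end{document}
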